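\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\renewcommand{\Im}{\mathrm{Im} \, }
\renewcommand{\Re}{\mathrm{Re} \, }
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\title[Absence of Localization in Dipolar Lattices]{Scaling Estimates for Dipole Moments and
Absence of Localization in Strongly Disordered Dipolar Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that dipole--dipole coupling prevents Anderson localization at strong disorder, as
predicted by Levitov, for random potentials with the Cauchy distribution. In every dimension
$d \ge 2$ the spectrum is almost surely purely singular continuous, and the upper transport
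exponent equals $1/d$. The main step is a scaling law for the total dipole moment of solutions.
\end{abstract}

\maketitle

\section{Introduction}

Let $d \ge 2$ and consider the random operator
\begin{equation}\label{oper}
[H\psi](x) = \sum_{y \in \Z^d} K(x-y)\psi(y) + \lambda V(x) \psi(x)
\end{equation}
on $\ell^2(\Z^d,\C^d) = \ell^2(\X)$, where $\X = \Z^d \times \{1,\ldots,d\}$. Here $K$ is a
bounded self-adjoint convolution, $\lambda > 0$, and $V$ is diagonal, with independent entries
$v_\xi$, $\xi \in \X$, of density $\pi^{-1}(1+v^2)^{-1}$. The main example is the dipole--dipole
coupling, for which $K(0) = 0$ and $K(x) = \Gamma(x)$ otherwise, with
\begin{equation}\label{dip}
\Gamma(x) = \frac{1}{|x|^d} \left( 1 - d \, \frac{x x^T}{|x|^2} \right).
\end{equation}

The decay rate in \eqref{dip} is the borderline case of localization theory. Anderson's original
argument \cite{A} needs a coupling that decays faster than $|x|^{-d}$. Levitov \cite{L1,L2} argued
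that at the dipolar rate a state has a fixed chance of meeting a resonance on each length scale.
He predicted that there is no localization however strong the disorder, that the states are
fractal, and that a wavepacket travels a distance of order $T^{1/d}$ in time $T$. See also
\cite{AAE,MFDQS}.

The rigorous results known to us stop short of this case. If $|K(x)| \le C|x|^{-\alpha}$ with
$\alpha > d$, then the spectrum is pure point for large $\lambda$ \cite{AM}; see
\cite{JM,Sh,SS} for other results on summable couplings. For the nearest-neighbor model in the
plane with uniformly distributed potential, the recent preprint \cite{O} gives pure point spectrum
at every disorder. Delocalization by resonances has been proved on trees \cite{AW1}, and continuous
spectrum has been proved for hierarchical models with independent random couplings, away from the
critical exponent \cite{SW1}. For a deterministic coupling, a count of resonances is not enough,
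because the states may screen their own far field. Such screening is believed to localize other
models with non-summable couplings \cite{DKSS}.

In this paper we determine the spectral type and the upper transport exponent of the dipolar
operator \eqref{oper} at strong disorder. Both agree with Levitov's prediction.

Fix $\xi = (0,j) \in \X$. Let $\mu$ be the spectral measure of $\delta_\xi$, and write
$$
G = (H-z)^{-1}, \qquad F(z) = \langle \delta_\xi, G \delta_\xi \rangle .
$$
With $B_L = \{ x \in \Z^d : |x|_\infty \le L \}$ and
$$
a(x,T) = \EE \, \frac{2}{T} \int_0^\infty e^{-2t/T} \, |(e^{-itH}\delta_\xi)(x)|^2 \, dt,
$$
the outside probabilities and the moments are
$$
P(L,T) = \sum_{x \notin B_L} a(x,T), \qquad \langle |X|^p \rangle (T) = \sum_x |x|^p a(x,T).
$$
The growth exponents $\beta^+(p)$ and $\beta^-(p)$ are the upper and lower limits of
$\log \langle |X|^p \rangle (T) / \log T$ as $T \to \infty$.

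Our strategy comes from work of Damanik and Tcheremchantsev \cite{DT} on one-dimensional operators.
They start from a scaling law, $\|u\|_L^2 \ge (1+\gamma) \|u\|_{kL}^2$, which says that solutions
gain a fixed factor on each scale. From it they deduce that a fixed fraction of the resolvent lies
beyond a distance determined by $\Im z$, and the Parseval formula turns this into a dynamical
bound. We follow the same route. There are no transfer matrices here, and the quantity that gains
a fixed factor on each scale is the total dipole moment $\sum_x u(x) \in \C^d$ of a solution, in
logarithmic mean. This gain is what excludes screening.

We state the hypotheses in terms of the symbol $\hat K(k)$, which is assumed to be smooth on the
torus away from $k = 0$. For $0 < |k|_\infty \le \pi$ and all multi-indices $\alpha$, they read:
\begin{itemize}
\item[(a)] $|\partial^\alpha \hat K(k)| \le C_\alpha |k|^{-|\alpha|}$.
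\item[(b)] There are real numbers $c_0$ and $c_1 \neq 0$ such that
$$
\left| \partial^\alpha \left( \hat K(k) - c_0 - c_1 \frac{k k^T}{|k|^2} \right) \right|
\le C_\alpha |k|^{1-|\alpha|}.
$$
\end{itemize}
Condition (b) implies (a). Below, $\lambda_0$ is a large constant and $C, c$ are positive
constants, all depending only on $K$. We put
$$
J = \{ E \in \R : E^2 + \lambda^2 \ge \lambda_0^2 \}, \qquad
\tau = \tau(E) = \frac{\lambda}{E^2 + \lambda^2}.
$$
Thus $J = \R$ when $\lambda \ge \lambda_0$, and $\tau \le 1/\lambda_0$ on $J$.

The first theorem limits transport from above.

\begin{theorem}\label{upper}
Assume {\rm (a)}. Almost surely, $H$ has no absolutely continuous spectrum in $J$. If
$\lambda \ge \lambda_0$, then
\begin{equation}\label{Pup}
P(L,T) \le C \, T L^{-d} \quad \text{for all } L, T \ge 1.
\end{equation}
\end{theorem}

In a localized phase, $\Im F(E+i\e)$ is typically of order $\e$. The scaling law improves this by
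a power.

\begin{theorem}\label{scal}
Assume {\rm (b)}. With $\kappa(E) = c \, \tau(E)^2$, we have for $E \in J$ and $0 < \e \le 1$,
\begin{equation}\label{logmean}
\EE \log \Im F(E+i\e) \ge \log \frac{c \, \e^{1-\kappa(E)}}{E^2+\lambda^2}.
\end{equation}
\end{theorem}

This estimate has the following spectral and dynamical consequences.

\begin{theorem}\label{main}
Assume {\rm (b)}.\\
{\rm (i)} Almost surely, $H$ has no eigenvalues in $J$, and for $\mu$-almost every $E \in J$,
\begin{equation}\label{pack}
\limsup_{\e \downarrow 0} \frac{\log \mu([E-\e,E+\e])}{\log \e} \ge \kappa(E).
\end{equation}
{\rm (ii)} If $\lambda \ge \lambda_0$, then there are $k, \sigma > 0$ such that
\begin{equation}\label{Plow}
\liminf_{T \to \infty} \frac{1}{\log T} \int_1^T P(k t^{1/d}, t) \, \frac{dt}{t} > 0,
\qquad \liminf_{T \to \infty} P(T^\sigma, T) > 0 .
\end{equation}
\end{theorem}

The dipolar coupling satisfies (b), and we arrive at our main result.

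\begin{theorem}\label{dipthm}
Let $d \ge 2$, let $K$ be the dipole--dipole coupling \eqref{dip}, and let
$\lambda \ge \lambda_0$. Almost surely, the spectrum of $H$ is $\R$ and is purely singular
continuous. Moreover,
$$
\beta^+(p) = \frac{p}{d} \quad \text{and} \quad \beta^-(p) > 0 \qquad \text{for } 0 < p < d.
$$
\end{theorem}

\noindent\textit{Remarks.} (i) If the factor $|x|^{-d}$ in \eqref{dip} is replaced by
$|x|^{-\alpha}$ with $\alpha > d$, the spectrum is pure point for large $\lambda$ by \cite{AM}. So
the decay condition of that paper cannot be relaxed to $\alpha = d$.\\[1mm]
(ii) For $\lambda < \lambda_0$, the spectrum is still purely singular continuous in $J$. In
particular, the tails of the spectrum are not localized at any disorder.\\[1mm]
(iii) Several other ideas are borrowed. Exact averaging of Cauchy potentials is due to Lloyd
\cite{Ll}, and the composition of scatterers with random phases to \cite{ATAF}. The induction in
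Section~\ref{upsec} is modeled on multiscale analysis \cite{FS}. Dipole moments and their mean
square are the variables of Levitov's heuristic renormalization. We control them by Herman's
subharmonicity argument \cite{H}, with a strict gain that comes from rotation of the dipole, as in
Furstenberg's theorem. Section~\ref{contsec} follows Simon and Wolff \cite{SW2} and uses a
zero-one law of the kind found in \cite{AW2}.

\medskip

Some questions remain open. The proofs use the Cauchy distribution in an essential way.
Theorem~\ref{scal} needs dipoles that can rotate, so for parallel dipoles we obtain only
Theorem~\ref{upper}. The bound \eqref{pack} concerns packing dimension and not Hausdorff
dimension, and we do not prove that $\beta^-(p) = p/d$.

Sections~\ref{upsec} and \ref{scalsec} contain the proofs of Theorems~\ref{upper} and \ref{scal}.
The two parts of Theorem~\ref{main} are proved in Sections~\ref{contsec} and \ref{outsec}, and
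Theorem~\ref{dipthm} in Section~\ref{dipsec}. The appendix supplies some standard kernel estimates.

\section{Proof of Theorem~\ref{upper}}\label{upsec}

We first rewrite $H$ as a scattering network with random phases and collect the averaging
estimates used throughout the paper. We then show that the network transmits weakly across an
annulus of any size.

Let $E \in J$, $0 < \e \le 1$, and $z = E+i\e$. We take $\lambda_0 \ge 2\|K\|+1$ and will
increase it finitely many times. Subsets of $\Z^d$ are also regarded as subsets of $\X$, and $1_D$
is the projection onto $\ell^2(D)$. The trace and Hilbert-Schmidt norms are $\|\cdot\|_1$ and
$\|\cdot\|_2$. Inner products are linear in the second argument. Define
$$
S = 1 + 2i\lambda (K-z-i\lambda)^{-1}, \qquad \Theta = (V+i)(V-i)^{-1}, \qquad
\Theta_D = \Theta 1_D .
$$
The entries of $\Theta$, which we call phases, are independent and uniform on the unit circle.
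With $s_0 = (z-i\lambda)/(z+i\lambda)$, the spectral theorem for $K$ gives
\begin{equation}\label{Sb}
c \e \tau \le 1 - S^*S \le C \e \tau, \qquad \|S-1\|^2 \le C\lambda\tau, \qquad
\|S - s_0\| \le C\tau .
\end{equation}
From $H - z = (K-z-i\lambda) + \lambda(V+i)$ one obtains
\begin{equation}\label{GS}
\begin{split}
2i\lambda G & = (S-1)(1-\Theta S)^{-1}(1-\Theta) \\
& = (1-\Theta) S (1-\Theta S)^{-1} (1-\Theta) - (1-\Theta).
\end{split}
\end{equation}

For a smooth function $\chi$ on $\R^d$ and $r \ge 1$, let
$$
[\chi]_r = \max_{|\alpha| \le 2d+1} \, \sup_{|y|_\infty \le 2r} r^{|\alpha|}
|\partial^\alpha \chi(y)| .
$$
Multiplying $\chi$ by a cutoff and expanding in a Fourier series, we find that for $y \in B_r$,
\begin{equation}\label{four}
\chi(y) = \sum_{m \in \Z^d} \chi_m e^{i m \cdot y/r}, \qquad
|\chi_m| \le C [\chi]_r (1+|m|)^{-2d-1}.
\end{equation}
The next lemma is proved in the appendix.

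\begin{lemma}\label{kernel}
Assume {\rm (a)}. On $\Z^d \setminus \{0\}$, the convolution kernel of $S$ agrees with a smooth
function $S(x)$ on $\R^d$ such that $|\partial^\alpha S(x)| \le C_\alpha \tau |x|^{-d-|\alpha|}$.
Moreover,
\begin{equation}\label{skip}
\|1_{B_R^c} S 1_{B_r}\|_1 \le C \tau (r/R)^{d/2} \quad \text{for } R \ge 3r \ge 3 .
\end{equation}
If {\rm (b)} holds, then $|S(x) - \beta \Gamma(x)| \le C \tau |x|^{-d-1}$ for $|x| \ge 1$, where
$\beta \in \C$ and $c\tau \le |\beta| \le C\tau$.
\end{lemma}

For an operator $Y$ with $\|Y\| < 1$ and a set $D \subseteq \X$, define
$$
W_D[Y] = \Theta_D (1 - Y\Theta_D)^{-1}, \qquad Y^D = 1_{D^c} \, Y (1-\Theta_D Y)^{-1} 1_{D^c}.
$$
Then $W_D[Y]$ acts in $\ell^2(D)$, and $(1-\Theta_D Y)^{-1} = 1 + W_D[Y] \, Y$. We write $W_D$
for $W_D[S]$. If $\phi$ vanishes on $D$, then $Y^D \phi$ is the restriction to $D^c$ of the
solution $h$ of $h = Y(\phi + \Theta_D h)$. In other words, the sites of $D$ reflect and all
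others absorb. This description shows that $\|Y^D\| \le \|Y\|$, and that
$(Y^D)^{D'} = Y^{D \cup D'}$ for disjoint $D, D'$.

Let $\theta$ be the phase at $\xi$, let $\Theta' = \Theta_{\X \setminus \{\xi\}}$, and put
$f = \langle \delta_\xi, S(1-\Theta' S)^{-1} \delta_\xi \rangle$. Then $|f| \le \|S\|$, and $f$
does not depend on $\theta$. The rank-one perturbation formula and \eqref{GS} give
\begin{equation}\label{rank1}
(1-\Theta S)^{-1}\delta_\xi = \frac{(1-\Theta' S)^{-1}\delta_\xi}{1-\theta f}
\end{equation}
and
\begin{equation}\label{Ff}
2\lambda F = \frac{i(1-\theta)(1-f)}{1-\theta f}, \qquad
4\lambda \, \Im F = \frac{|1-\theta|^2 (1-|f|^2)}{|1-\theta f|^2}.
\end{equation}

We will often use the following \emph{averaging principle}. Multiplying the phases in a given set
by a common $w$ with $|w|=1$ does not change their law, and the operators $W_D[Y]$ are analytic in
$w$ near the closed unit disk. Hence averaging an analytic expression over these phases amounts to
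setting them equal to zero. By subharmonicity, the average of the logarithm of its norm is at
least the value at zero.

\begin{lemma}\label{aver}
Let $Y$ be non-random with $\|Y\| < 1$, and let $D \subseteq \X$.\\
{\rm (i)} If $h = (1-Y\Theta_D)^{-1}\phi$, then
\begin{equation}\label{flux}
\|1_{D^c} h\|^2 + \langle \Theta_D h, (1-Y^*Y) \Theta_D h \rangle
= 2 \, \Re \langle \phi, h \rangle - \|\phi\|^2 .
\end{equation}
The mean of this quantity is $\|\phi\|^2$, even if we condition on the phases in a set on which
$\phi$ vanishes.\\
{\rm (ii)} If $M$ is trace class, then both $\EE \|1_{D^c}(1-Y\Theta_D)^{-1} M\|_1^2$ and
$\EE \|M (1-\Theta_D Y)^{-1} 1_{D^c}\|_1^2$ are at most $\|M\|_1^2$.\\
{\rm (iii)} If $M, M'$ are Hilbert-Schmidt, then
$\EE \|M \, W_D[Y] \, M'\|_2^{1/2} \le C (\|M\|_2 \|M'\|_2)^{1/2}$.
\end{lemma}

\begin{proof}
Both sides of \eqref{flux} equal $\|h\|^2 - \|h-\phi\|^2$, and the averaging principle gives the
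mean. For (ii), apply (i) to each term in the singular value decomposition of $M$ and use
Minkowski's inequality. The second bound follows by taking adjoints.

Part (iii) is a unitary version of an estimate in \cite{AENSS}. The function
$w \mapsto \langle \phi, (1-wY\Theta_D)^{-1}\phi \rangle$ has positive real part in the disk. By
Kolmogorov's inequality and polarization,
$$
\EE |\langle \phi, W_D[Y] \phi' \rangle|^{1/2} \le C (\|\phi\| \, \|\phi'\|)^{1/2}.
$$
Apply this with $\phi = M^*\gamma$ and $\phi' = M'\gamma'$, where $\gamma, \gamma'$ are
independent standard Gaussian vectors. The claim follows because
$\EE |\langle \gamma, N \gamma' \rangle|^{1/2} \ge c \|N\|_2^{1/2}$ for every Hilbert-Schmidt
operator $N$, by the Khintchine-Kahane inequality.
\end{proof}

\begin{lemma}\label{close}
Let $Y$ be non-random with $\|Y\| < 1$. Let $D$ be finite and disjoint from the sets $I$ and $O$,
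and put $s = \|1_D Y 1_I\|_1$ and $t = \|1_O Y 1_D\|_1$. Then
$$
\EE \|1_O (Y^D - Y) 1_I\|_1 \le \min \{ s, \, t, \, C (st)^{2/3} \}.
$$
\end{lemma}

\begin{proof}
The operator in question equals
$$
1_O Y \, W_D[Y] \, Y 1_I = 1_O (1-Y\Theta_D)^{-1} 1_D Y 1_I
= 1_O Y 1_D (1-\Theta_D Y)^{-1} 1_I .
$$
Let $Z$ be its trace norm. The last two forms and Lemma~\ref{aver}(ii) give
$\EE Z^2 \le \min\{s,t\}^2 \le st$. In the first form, factor $1_O Y 1_D$ into two operators of
Hilbert-Schmidt norm $t^{1/2}$. Lemma~\ref{aver}(iii) then gives $\EE Z^{1/2} \le C(st)^{1/2}$.
Finally, $\EE Z \le (\EE Z^{1/2})^{2/3} (\EE Z^2)^{1/3}$.
\end{proof}

For $1 \le r < R$, we measure transmission across an annulus by
$$
g(r,R) = \sup_{D \text{ finite}} \EE \|1_{B_R^c} S^D 1_{B_r}\|_1 .
$$

\begin{prop}\label{cond}
Assume {\rm (a)}. If $\lambda_0$ is large enough, then
\begin{equation}\label{gb}
g(r,R) \le C \tau \left( \frac{R}{R-r} \right)^d .
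\end{equation}
Moreover, $g(1,R) \to 0$ as $R \to \infty$, uniformly in $\e$.
\end{prop}

\begin{proof}
Put $I = B_r$ and $O = B_R^c$. If $D' \subseteq I$, then
$$
1_O Y^{D'} 1_I = (1_O Y 1_I) (1-\Theta_{D'} Y)^{-1} 1_{I \setminus D'},
$$
and there is a symmetric formula for $D' \subseteq O$. By Lemma~\ref{aver}(ii), adding such sets
to $D$ does not increase the mean trace norm. So we may assume that
$D \subseteq B_R \setminus B_r$. Lemma~\ref{close} and \eqref{Sb} then give the crude bound
\begin{equation}\label{crude}
g(r,R) \le 2 \|(S-s_0) 1_I\|_1 \le C \tau r^d .
\end{equation}

We claim that for $r < r_1 < r_2 < R$ with $r_2 \ge 3r_1$,
\begin{equation}\label{series}
g(r,R) \le C \big( g(r,r_1) \, g(r_2,R) \big)^{2/3} + C \tau (r_1/r_2)^{d/2}.
\end{equation}
Let $D_1 = D \cap B_{r_1}$, $D_2 = D \setminus B_{r_2}$, $N = B_{r_2} \setminus B_{r_1}$, and
$M = 1_{B_{r_2}^c} S 1_{B_{r_1}}$. We have
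$$
1_{B_{r_2}^c} S^{D_1} 1_I = M (1-\Theta_{D_1} S)^{-1} 1_I, \qquad
1_O S^{D_2} 1_{B_{r_1}} = 1_O (1-S\Theta_{D_2})^{-1} M .
$$
By Lemma~\ref{aver}(ii), both operators have mean trace norm at most $\|M\|_1$. Let
$Y = S^{D_1 \cup D_2}$. Apply Lemma~\ref{close} once to $S^{D_1}$ and $D_2$, and once to
$S^{D_2}$ and $D_1$. This shows that
$$
s' = \|1_{N \cup O} (Y - S^{D_1}) 1_I\|_1 \quad \text{and} \quad
t' = \|1_O (Y - S^{D_2}) 1_N\|_1
$$
have mean at most $\|M\|_1$. In particular, $\EE \|1_O Y 1_I\|_1 \le 2\|M\|_1$.

The variables $s = \|1_N S^{D_1} 1_I\|_1$ and $t = \|1_O S^{D_2} 1_N\|_1$ are independent, with
means at most $g(r,r_1)$ and $g(r_2,R)$. Since $S^D = Y^{D \cap N}$, Lemma~\ref{close} bounds the
conditional mean of $\|1_O(S^D - Y)1_I\|_1$ by
$$
\min \big\{ s+s', \, t+t', \, C ((s+s')(t+t'))^{2/3} \big\} \le 2s' + 2t' + C (4st)^{2/3}.
$$
Taking expectations and using Jensen's inequality and \eqref{skip}, we obtain \eqref{series}.

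Covering $B_r$ by translates of $B_\ell$ shows that
\begin{equation}\label{cover}
g(r,R) \le C (1+r/\ell)^d \, g(\ell,7\ell) \quad \text{if } R \ge r + 7\ell .
\end{equation}
Use \eqref{series} with the radii $8\ell, 15\ell, 45\ell, 56\ell$, and then \eqref{cover}. The
result is
$$
g(8\ell,56\ell) \le C \, g(\ell,7\ell)^{4/3} + C\tau .
$$
Since $g(1,7) \le C\tau$ and $\tau$ is small, induction gives $g(\ell,7\ell) \le C\tau$ for all
$\ell = 8^n$. Now \eqref{gb} follows from \eqref{cover} if $R - r \ge 7$, and from \eqref{crude}
otherwise.

Let $g_*(\rho)$ be the supremum of $g(r,\rho r)$ over $r$ and $\e$. It is non-increasing. For
$\rho \ge 3$ it is at most $C\tau$, and \eqref{series} gives
$g_*(\rho^3) \le C g_*(\rho)^{4/3} + C\rho^{-d/2}$. Its limit $g_\infty$ therefore obeys
$g_\infty \le C g_\infty^{4/3}$ and $g_\infty \le C\tau$, which forces $g_\infty = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}.]
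Let $D = B_R \setminus \{\xi\}$, $f_R = \langle \delta_\xi, S^D \delta_\xi \rangle$, and
$u = (1-\Theta_D S)^{-1}\delta_\xi$.Comparing $\|u\|^2$ and $\|Su\|^2$, we find
$$
1 - |f_R|^2 = \|1_{B_R^c} S^D \delta_\xi\|^2 + \langle u, (1-S^*S) u \rangle .
$$
The first term has mean at most $g(1,R)$. The second is at most $\min\{1, C\e\|u\|^2\}$, and
$\EE \|u\|^{1/2} \le C R^{d/4}$ by Lemma~\ref{aver}(iii). So its mean tends to zero with $\e$.
Since $f_R$ is a conditional expectation of $f$, we have $\EE |f|^2 \ge \EE |f_R|^2$.
Proposition~\ref{cond} now gives $\EE (1-|f|^2) \to 0$ as $\e \to 0$, and hence
$\EE (\Im F)^{1/4} \to 0$ by \eqref{Ff}. By Fatou's lemma and Fubini's theorem, almost surely
$\Im F(E+i0) = 0$ for almost every $E \in J$. The same holds for every basis vector, and the first
assertion follows.

Now let $\lambda \ge \lambda_0$, and put $I = B_r$, $O = B_{3r}^c$, $D = B_{3r} \setminus B_r$,
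and $M = 1_O S^D 1_I$. For $\phi \in \ell^2(I)$, let $u = (1-\Theta S)^{-1}\phi$ and $h = Su$, so
that $h = S(1_I u + \Theta_{I^c} h)$. If $h'$ solves $h' = S(1_I u + \Theta_D h')$, then
$1_O h' = Mu$. Subtracting the two equations gives $h - h' + Mu = (1-S\Theta_{I^c})^{-1} Mu$. We
restrict this to $O$ and use \eqref{GS} to get
\begin{equation}\label{factor}
2i\lambda \, 1_O G 1_I = 1_O (1-\Theta_{I^c})(1-S\Theta_{I^c})^{-1} \, M \,
(1-\Theta S)^{-1}(1-\Theta) 1_I .
\end{equation}

Condition on the phases in $D$, which determine $M$. For a unit vector $\phi \in \ell^2(O)$ and
$h = (1-S\Theta_{I^c})^{-1}\phi$, Lemma~\ref{aver}(i) and \eqref{Sb} give
$\EE \|\Theta_{I^c} h\|^2 \le C/(\e\tau)$. Since
$(1-\Theta_{I^c})h = \phi + (S-1)\Theta_{I^c}h$, it follows that
$\EE \|(1-\Theta_{I^c})h\|^2 \le C\lambda/\e$. The adjoint of the factor to the right of $M$ in
\eqref{factor} obeys the same bound on $\ell^2(I)$. The singular value decomposition of $M$, the
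Cauchy-Schwarz inequality, and \eqref{gb} yield $\EE \|1_O G 1_I\|_1 \le C\tau/\e$. Using
$\|G\| \le 1/\e$ and translation invariance, we conclude that
$$
|B_r| \, \EE \|1_{B_{4r}^c} G\delta_\xi\|^2 \le \EE \|1_O G 1_I\|_2^2 \le C\tau \e^{-2}.
$$
Insert this in the Parseval formula
\begin{equation}\label{pars}
P(L,T) = \frac{\e}{\pi} \int_\R \EE \|1_{B_L^c} G \delta_\xi\|^2 \, dE, \qquad \e = \frac1T .
\end{equation}
Since $\int \tau(E) \, dE = \pi$, we obtain \eqref{Pup} for $L \ge 4$. For $L < 4$ it is trivial.
\end{proof}

\section{Proof of Theorem~\ref{scal}}\label{scalsec}

We now assume (b). The plan is to start with all sites absorbing and to switch on the phases in a
sequence of cubes of growing size. Each cube acts as a weak scatterer, and we place it so that it
turns the dipole moment of the solution. We first check that a cube responds to a constant field
in proportion to its volume. For a cube $Q$, define the $d \times d$ matrix $\Pi_Q$ by
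$$
\langle \eta, \Pi_Q \eta' \rangle = |Q|^{-1} \langle 1_Q \eta, W_Q 1_Q \eta' \rangle,
\qquad \eta, \eta' \in \C^d .
$$

\begin{lemma}\label{polar}
If $\lambda_0$ is large enough, there is an integer $r_0$ with the following property. For every
unit vector $\eta \in \C^d$ and $Q = B_r$ with $r_0 \le r \le \e^{-1/d}$,
$$
\PP \left( |\langle \eta, \Pi_Q \eta \rangle| \ge 1/4 \right) \ge 1/2 .
$$
\end{lemma}

\begin{proof}
Let $\phi = |Q|^{-1/2} 1_Q \eta$ and $h = (1-S\Theta_Q)^{-1}\phi = \phi + S W_Q \phi$. The
identity \eqref{flux} can be written as
$$
1 + 2 \, \Re \big( s_0 \langle \eta, \Pi_Q \eta \rangle \big) = \|1_{Q^c} h\|^2 +
\langle W_Q\phi, (1-S^*S) W_Q\phi \rangle - 2 \, \Re \langle \phi, (S-s_0) W_Q \phi \rangle .
$$
As $|s_0| \le 1$, it suffices to show that the right-hand side is small in probability. By
Lemma~\ref{aver}(iii), \eqref{Sb}, and $\e|Q| \le C$, the absolute moments of order $1/4$ of the
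last two terms are at most $C\tau^{1/4}$.

For the first term, let $0 < \delta < 1/2$ and $I = B_{(1-\delta)r}$. Split $h = h_1 + h_2$
according to $\phi = 1_I\phi + 1_{I^c}\phi$. Lemma~\ref{aver}(i) gives
$\EE \|1_{Q^c} h_2\|^2 \le C(\delta + 1/r)$. With $Y = S^{Q \setminus I}$, we have
$1_{Q^c} h_1 = (1_{Q^c} Y 1_I) \, W_I[Y] \phi$. So Lemma~\ref{aver}(iii) and \eqref{gb} give
$\EE \|1_{Q^c} h_1\|^{1/2} \le C(\tau\delta^{-d})^{1/2}$. Choose first $\delta$ small, and then
$r_0$ and $\lambda_0$ large.
\end{proof}

For a finite set $A \subset \Z^d$, define the solution $u_A$ and its dipole moment by
$$
u_A = (1-\Theta_A S)^{-1}\delta_\xi, \qquad \Phi_A = \sum_{x \in \Z^d} u_A(x) \in \C^d .
$$
Note that $u_A$ is supported in $A \cup \{0\}$. Given the phases in $A$, we call an integer
$r \ge r_0$ a \emph{radius} of $A$ if $A \subseteq B_r$, $\Phi_A \neq 0$, and all smooth
$\chi, \chi' : \R^d \to \C^d$ satisfy
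\begin{equation}\label{rad}
|\langle \chi - \chi(0), u_A \rangle| \le |\Phi_A| \, [\chi - \chi(0)]_r, \qquad
|\langle \chi, W_A \chi' \rangle| \le r^d \, [\chi]_r [\chi']_r .
\end{equation}
Seen from far beyond this radius, $u_A$ looks like a point dipole and $A$ scatters weakly. The
following scaling law is the heart of the paper.

\begin{prop}\label{gain}
There is an integer $\Lambda$, depending only on $K$, with the following property. Fix a finite
set $A$, the phases in $A$, and a radius $r \le \e^{-1/d}$ of $A$. Then there is a cube
$Q \subset B_{2\Lambda r} \setminus B_r$ such that $A' = A \cup Q$ almost surely has a radius
$r' \ge 2r$, and
\begin{equation}\label{step}
\EE \log \frac{|\Phi_{A'}|}{|\Phi_A|} \ge c\tau^2, \qquad \EE \log \frac{r'}{r} \le C .
\end{equation}
The expectations are over the phases in $Q$.
\end{prop}

\begin{proof}
Write $\Phi = \Phi_A$ and $\Phi' = \Phi_{A'}$. After multiplying the source $\delta_\xi$ by a
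constant, we may assume that $|\Phi| = 1$. Let $\Lambda \ge 8$ and $Q = \Lambda r n + B_r$, where
$n \in \Z^d$ with $|n|_\infty = 1$ will be chosen below. Denote by $[\,\cdot\,]_Q$ the norm
$[\,\cdot\,]_r$ recentered at $\Lambda r n$. Until $\Lambda$ is fixed, no constant depends on it.

Near $Q$, the function $Su_A$ has a smooth extension given by the kernel $S(x)$. Apply
\eqref{rad} to $y \mapsto S(x-y)$ and its $x$-derivatives. By Lemma~\ref{kernel},
\begin{equation}\label{field}
[Su_A]_Q \le \frac{C\tau}{(\Lambda r)^d}, \qquad
\sup_Q \left| Su_A - \frac{\beta \, \Gamma(n)\Phi}{(\Lambda r)^d} \right|
\le \frac{C\tau}{\Lambda (\Lambda r)^d}.
\end{equation}
In the same way, and using \eqref{four} for the trace norm,
\begin{equation}\label{back}
[SW_A\chi]_Q + [S^*W_A^*\chi]_Q \le C\Lambda^{-d} [\chi]_r, \qquad
\|1_Q S W_A S 1_Q\|_1 \le C\Lambda^{-2d}.
\end{equation}
Put $W' = W_Q[S^A]$. Eliminating the sites of $A$ gives the identities
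\begin{equation}\label{update}
u_{A'} = u_A + (1+W_A S) W' S u_A, \qquad W_{A'} = W_A + (1+W_A S) W' (1+SW_A).
\end{equation}
Let $\Xi$ be the best constant in the inequality
$|\langle \chi, W'\chi' \rangle| \le \Xi \, r^d [\chi]_Q [\chi']_Q$. By \eqref{four} and
Lemma~\ref{aver}(iii), $\EE \, \Xi^{1/2} \le C$. With $L = 2\Lambda r$, it follows from
\eqref{rad} and \eqref{field}--\eqref{update} that
\begin{equation}\label{new}
|\langle \chi, u_{A'} - u_A \rangle| \le C\Lambda^{-d} \, \Xi \, [\chi]_L, \qquad
|\langle \chi, W_{A'}\chi' \rangle| \le C(1+\Xi) \, r^d [\chi]_L [\chi']_L .
\end{equation}
In particular, $|\Phi' - \Phi| \le C\Lambda^{-d} \, \Xi$.

Next, we claim that for every unit vector $\eta \in \C^d$,
\begin{equation}\label{kick}
\langle \eta, \Phi' - \Phi \rangle = \frac{\beta |Q|}{(\Lambda r)^d}
\big( \langle \eta, \Pi_Q \Gamma(n) \Phi \rangle + \mathcal{E} \big), \qquad
\EE |\mathcal{E}|^{1/4} \le C\Lambda^{-1/4}.
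\end{equation}
Indeed, the left-hand side is $\langle \eta + S^*W_A^*\eta, W' S u_A \rangle$, where $\eta$ is
viewed as a constant function. By \eqref{field}, \eqref{back}, and Lemma~\ref{aver}(iii), we may
drop $S^*W_A^*\eta$ and replace $Su_A$ by its leading term, with errors of the stated size. It
remains to replace $W'$ by $W_Q$. We have $W' - W_Q = W_Q (1_Q S W_A S 1_Q) W'$. Factor the
middle operator into two Hilbert-Schmidt operators and apply the Cauchy-Schwarz inequality and
Lemma~\ref{aver}(iii). This contributes at most $C\Lambda^{-d/2}$ to $\EE|\mathcal{E}|^{1/4}$,
and \eqref{kick} is proved.

We now choose $\eta$ and $n$. Up to a factor of modulus one,
$\Phi = (\cos t) \, e + i (\sin t) \, e'$ with real orthonormal vectors $e, e'$. Then
$\eta = (e e'^T + e' e^T)\Phi$ is a unit vector orthogonal to $\Phi$. The matrices $\Gamma(n)$
with $|n|_\infty = 1$ span the traceless symmetric matrices. Hence
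$\eta = \sum_n b_n \Gamma(n)\Phi$ with $\sum_n |b_n| \le C$. The law of $\Pi_Q$ does not depend
on the position of $Q$. So by Lemma~\ref{polar}, there is an $n$ such that
$$
\PP \big( |\langle \eta, \Pi_Q \Gamma(n)\Phi \rangle| \ge c \big) \ge c .
$$
We take this $n$ and fix $\Lambda$ large. By \eqref{new} and \eqref{kick}, with probability at
least $c$ we have both $|\langle \eta, \Phi' \rangle| \ge c\tau$ and $|\Phi'| \le 2$. Now
$$
\log |\Phi'| \ge \log |\langle \Phi, \Phi' \rangle| + \frac12 \log \left( 1 +
\frac{|\langle \eta, \Phi' \rangle|^2}{|\langle \Phi, \Phi' \rangle|^2} \right).
$$
The first term has non-negative mean by the averaging principle. The second is non-negative, and
it exceeds $c\tau^2$ with probability at least $c$. This proves the first bound in \eqref{step}.

Finally, if $\chi(0) = 0$ and $r' \ge L$, then $[\chi]_L \le C(L/r')[\chi]_{r'}$. By \eqref{rad}
and \eqref{new},
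$$
r' = \left\lceil C L (1+\Xi) (1+|\Phi'|^{-1}) \right\rceil
$$
is therefore a radius of $A'$. Since $\EE \log^+ |\Phi'| \le C$ and $\EE \log |\Phi'| \ge 0$, we
have $\EE \log^+ |\Phi'|^{-1} \le C$. The second bound in \eqref{step} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{scal}.]
The empty set $A_0$ has radius $r_0$, and $|\Phi_{A_0}| = 1$. Iterating Proposition~\ref{gain},
we obtain random sets $A_m$ with radii $r_m$. We stop at the first index $\nu$ with
$r_\nu > \e^{-1/d}$. This is a bounded stopping time, so \eqref{step} gives
$$
\EE \log |\Phi_{A_\nu}| \ge c\tau^2 \, \EE \nu, \qquad
C \, \EE \nu \ge \log ( \e^{-1/d}/r_0 ).
$$
Thus, with $\kappa = c\tau^2$,
\begin{equation}\label{growth}
\EE \log |\Phi_{A_\nu}|^2 \ge \kappa \log (1/\e) - C .
\end{equation}
Note that $A_\nu \subseteq B_R$ for $R = 2\Lambda\e^{-1/d}$.

We play this lower bound against an upper bound in mean square. For $x \in B_R$, let
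$$
Z_x = \sum_{y \in B_{2R}} \left[ (1-\Theta S)^{-1} \delta_{(x,j)} \right] (y) \in \C^d .
$$
If $e_1, \ldots, e_d$ is the standard basis of $\C^d$, then Lemma~\ref{aver}(i) and \eqref{Sb}
give
$$
\sum_{x \in B_R} \EE |Z_x|^2 \le \sum_{l=1}^d \EE \|(1-S^*\Theta^*)^{-1} 1_{B_{2R}} e_l\|^2
\le \frac{C |B_{2R}|}{\e\tau}.
$$
Hence $\EE|Z_x|^2 \le C/(\e\tau)$ for some $x$. Translating this $x$ to the origin, we find a
non-random cube $B \supseteq B_R$ such that
$$
Z = \sum_{y \in B} \left[ (1-\Theta S)^{-1}\delta_\xi \right] (y) \quad \text{obeys} \quad
\EE |Z|^2 \le \frac{C}{\e\tau}.
$$
The event $\{A_\nu = A\}$ depends only on the phases in $A$, and setting all other phases equal to
zero turns $Z$ into $\Phi_A$. By the averaging principle, \eqref{growth} holds with $Z$ in place
of $\Phi_{A_\nu}$.

By \eqref{rank1}, $Z = Z'/(1-\theta f)$, where $Z'$ does not depend on $\theta$. The
$\theta$-averages of $\log|Z|$ and $|Z|^2$ are $\log|Z'|$ and $|Z'|^2/(1-|f|^2)$. Jensen's
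inequality gives
$$
\kappa \log (1/\e) - C - \EE \log (1-|f|^2) \le \EE \log \frac{|Z'|^2}{1-|f|^2}
\le \log \frac{C}{\e\tau}.
$$
By \eqref{Ff}, $\EE \log (1-|f|^2) = \EE \log (4\lambda \, \Im F)$, and \eqref{logmean} follows.
\end{proof}

\section{Continuity of the Spectral Measures}\label{contsec}

Here we turn the mean bound \eqref{logmean} into an almost sure statement.

\begin{proof}[Proof of Theorem~\ref{main}{\rm (i)}.]
For $E \in J$ and $\zeta \in \X$, let
$$
\gamma_\zeta = \limsup_{\e \downarrow 0} \frac{\log \|G\delta_\zeta\|^2}{\log (1/\e)} .
$$
Since $\|G\delta_\xi\|^2 = \e^{-1} \Im F \le \e^{-2}$, Theorem~\ref{scal} and Fatou's lemma give
$\EE \gamma_\xi \ge \kappa(E)$.

Call $\zeta \neq \zeta'$ neighbors if $\langle \delta_{\zeta'}, K\delta_\zeta \rangle \neq 0$. By
(b), $K(x)$ is a non-zero multiple of $\Gamma(x)$ up to $O(|x|^{-d-1})$; see the appendix. So all
entries of $K(x)$ are non-zero for large $x$ in some open cone, and any two points of $\X$ have a
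common neighbor. If $\zeta, \zeta'$ are equal or neighbors, then
$\langle \delta_{\zeta'}, G\delta_\zeta \rangle$ is the Borel transform of a non-zero complex
measure. Therefore, for almost every $E$, it almost surely has a finite non-zero limit as
$\e \downarrow 0$. Fix such an $E \in J$.

Let $\zeta, \zeta'$ be neighbors. Replace $v_{\zeta'}$ by an independent copy, and mark the new
quantities with a tilde. For all $\phi$,
$$
G\phi - \tilde G\phi = \lambda (\tilde v_{\zeta'} - v_{\zeta'}) \,
\langle \delta_{\zeta'}, \tilde G\phi \rangle \, G\delta_{\zeta'} .
$$
The choice $\phi = \delta_{\zeta'}$ shows that $\tilde\gamma_{\zeta'} \le \gamma_{\zeta'}$, and by
symmetry the two are equal. The choice $\phi = \delta_\zeta$ shows that
$\gamma_{\zeta'} \le \max\{\gamma_\zeta, \tilde\gamma_\zeta\}$. Thus the events
$\{\gamma_\zeta < \gamma_{\zeta'}\}$ and $\{\tilde\gamma_\zeta < \tilde\gamma_{\zeta'}\}$ are
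almost surely disjoint. Given the other entries of $V$, they are independent and equally likely,
so they have probability zero. It follows that $\gamma_\zeta$ almost surely does not depend on
$\zeta$. By ergodicity it is constant, and hence $\gamma_\xi \ge \kappa(E)$ almost surely.

The function $\Sigma = \Im(-1/F) = \e \|G\delta_\xi\|^2/|F|^2$ does not depend on $v_\xi$. By
what we have shown and Fubini's theorem, the set
$$
N = \Big\{ E \in J : \limsup_{\e \downarrow 0}
\frac{\log (\Sigma(E+i\e)/\e)}{\log(1/\e)} < \kappa(E) \Big\}
$$
almost surely has Lebesgue measure zero. It does not depend on $v_\xi$, so the spectral averaging
formula $\int \mu(N) \, dv_\xi = |N|/\lambda$ (see \cite{SW2}) gives $\mu(N) = 0$ almost surely.
Since
$$
\mu([E-\e,E+\e]) \le 2\e \, \Im F \le 2\e/\Sigma,
$$
we obtain \eqref{pack}. In particular, $\mu$ has no atoms in $J$. This holds for every basis
vector, so $H$ has no eigenvalues in $J$.
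\end{proof}

\section{Lower Bounds for Outside Probabilities}\label{outsec}

As in \cite{DT}, we show that a fixed fraction of the resolvent lies far from the origin, and then
integrate over the energy. In this section $\lambda \ge \lambda_0$ is fixed and constants may
depend on it. We take $E \in [0,1]$ and let $\kappa$ be the minimum of $\kappa(E)$ on this
interval.

\begin{proof}[Proof of Theorem~\ref{main}{\rm (ii)}.]
Put $\psi = G\delta_\xi$ and $q(L,\e) = \|1_{B_L^c}\psi\|^2/\|\psi\|^2$. By \eqref{GS} and
\eqref{rank1}, $q$ does not depend on $\theta$. Averaging \eqref{Ff} over $\theta$, we get
$$
\e \, \EE \|1_{B_L^c}\psi\|^2 = \EE (q \, \Im F) = \frac{1}{2\lambda} \EE \big( q \, \Re (1-f) \big)
\ge \frac{1}{4\lambda} \EE \big( q \, |1-f|^2 \big).
$$
The averaging principle gives
$\EE \log|1-f| \ge \log |\langle \delta_\xi, (1-S)\delta_\xi \rangle| \ge -C$. As $|1-f| \le 2$,
the probability that $|1-f| < s$ tends to zero with $s$, uniformly in $E$ and $\e$. By
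\eqref{pars}, for every $\delta > 0$ there is thus $c_\delta > 0$ such that
\begin{equation}\label{Pq}
P(L,T) \ge c_\delta \left( \int_0^1 \EE \, q(L,1/T) \, dE - \delta \right).
\end{equation}

Theorem~\ref{scal} says that
\begin{equation}\label{psi}
\EE \log \|\psi\|^2 \ge \kappa \log (1/\e) - C .
\end{equation}
On the other hand, by the spectral theorem,
$$
-\e \frac{\partial}{\partial\e} \log \|\psi\|^2 = \frac{2\e^2 \|G\psi\|^2}{\|\psi\|^2}
\le 4 q(L,\e) + 4\e^2 \|G 1_{B_L}\|_2^2 .
$$
Since $\EE \, \Im F \le 1/\lambda$, the last term has mean at most $C\e(1+L^d)$. Take
$L = k\e^{-1/d}$ with $Ck^d \le \kappa/2$, and integrate with respect to $d\e/\e$ over $[1/T,1]$.
As $\|\psi\| \le 1$ for $\e = 1$, \eqref{psi} yields
$$
\int_1^T \EE \, q(kt^{1/d}, 1/t) \, \frac{dt}{t} \ge \frac{\kappa}{8} \log T - C .
$$
Together with \eqref{Pq} for $\delta = \kappa/16$, this proves the first bound in \eqref{Plow}.

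For the second, let $\e = 1/T$ be small. From \eqref{psi} and $\|\psi\| \le T$, we see that
$\|\psi\|^2 \ge T^{\kappa/2}$ with probability at least $\kappa/5$. By \eqref{GS} and
Lemma~\ref{aver}(iii), $\EE \|1_{B_L}\psi\|^{1/2} \le CL^{d/4}$ for $L \ge 1$. With
$\sigma = \kappa/(4d)$, it follows that $\EE \, q(T^\sigma,1/T) \ge \kappa/6$ for large $T$. Now
apply \eqref{Pq} again.
\end{proof}

\section{Application to Dipolar Lattices}\label{dipsec}

It remains to verify condition (b) for the coupling \eqref{dip}. We use the classical fact that
the principal value distribution $\Gamma$ on $\R^d$ has the Fourier transform
\begin{equation}\label{FT}
\hat\Gamma(k) = \omega_d \left( \frac{kk^T}{|k|^2} - \frac1d \right),
\end{equation}
where $\omega_d$ is the area of the unit sphere in $\R^d$; see \cite[Chapter~III]{St}.

\begin{proof}[Proof of Theorem~\ref{dipthm}.]
Let $\vartheta$ be a smooth radial function that vanishes near $0$ and equals $1$ for
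$|x| \ge 1/2$. Then $K$ is the restriction of $\vartheta\Gamma$ to $\Z^d$. The distribution
$(1-\vartheta)\Gamma$ has compact support, so the Fourier transform of $\vartheta\Gamma$ differs
from \eqref{FT} by a smooth function. This transform and its derivatives decay rapidly at
infinity. By Poisson summation, $\hat K$ is smooth away from $k = 0$, and near $k = 0$ it equals
$\omega_d \, kk^T/|k|^2$ plus a smooth function. By cubic symmetry, the value of the latter at $0$
is a multiple of the identity. Thus $K$ is bounded and (b) holds.

By \eqref{GS} and the averaging principle,
$\EE F(z) = \langle \delta_\xi, (K-z-i\lambda)^{-1}\delta_\xi \rangle$. The density of states is
therefore positive everywhere, and the almost sure spectrum is $\R$. It is purely singular
continuous by Theorems~\ref{upper} and \ref{main}.

For $0 < p < d$, the bound \eqref{Pup} gives $\langle |X|^p \rangle(T) \le C_p T^{p/d}$. Since
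$\langle |X|^p \rangle(T) \ge L^p P(L,T)$, the two bounds in \eqref{Plow} give
$\beta^+(p) \ge p/d$ and $\beta^-(p) \ge \sigma p$.
\end{proof}

\noindent\textit{Remark.} Condition (b) is preserved if a real multiple of the discrete Laplacian
is added to $K$. So Theorem~\ref{dipthm} also applies to the nearest-neighbor model perturbed by
any non-zero real multiple of the dipolar coupling, with $\lambda_0$ depending on that multiple.

\begin{appendix}

\section{The Kernel of $S$}

Suppose that $m$ is compactly supported in $\R^d$ and
$|\partial^\alpha m(k)| \le C_\alpha |k|^{s-|\alpha|}$ for all $\alpha$, where $s \ge 0$. Then
its inverse Fourier transform obeys
\begin{equation}\label{dyadic}
|\check m(x)| \le C (1+|x|)^{-d-s}.
\end{equation}
Indeed, after a smooth dyadic decomposition and integration by parts, the piece with
$|k| \sim 2^{-n}$ contributes at most $C 2^{-n(d+s)} (1+2^{-n}|x|)^{-d-s-1}$.

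\begin{proof}[Proof of Lemma~\ref{kernel}.]
Put $z' = z+i\lambda$. The symbol of $S - s_0$ is
$2i\lambda (z')^{-1} \hat K (\hat K - z')^{-1}$. Since $|z'| \ge 2\|K\|+1$, it satisfies the
bounds in (a) with an extra factor $\tau$. Multiply it by a function in
$C_c^\infty((-2\pi,2\pi)^d)$ whose translates by $2\pi\Z^d$ sum to one, and let $S(x)$ be the
inverse Fourier transform of the product. On $\Z^d$ this is the kernel of $S - s_0$, and
\eqref{dyadic} gives the bounds on its derivatives.

For $|x|_\infty > R \ge 3r$, we have $[S(x-\cdot)]_r \le C\tau|x|^{-d}$. The expansion
\eqref{four} in the second variable writes $1_{B_R^c} S 1_{B_r}$ as a sum over $m \in \Z^d$ of
operators of rank at most $d$ and norm at most $C\tau (r/R)^{d/2} (1+|m|)^{-2d-1}$. This proves
\eqref{skip}.

Now assume (b). The matrix $kk^T/|k|^2$ is a projection. By the resolvent identity, the symbol of
$S$ near $k = 0$ is the sum of a constant, the term
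$$
\beta \omega_d \frac{kk^T}{|k|^2}, \qquad
\beta \omega_d = \frac{-2i\lambda c_1}{(c_0 - z')(c_0 + c_1 - z')},
$$
and a remainder whose derivatives are bounded by $C_\alpha \tau |k|^{1-|\alpha|}$. Since $|c_0|$
and $|c_0+c_1|$ are at most $\|K\|$, we have $c\tau \le |\beta| \le C\tau$. The asymptotic formula
for $S(x)$ follows from \eqref{FT} and from \eqref{dyadic} with $s = 1$. The same argument gives
$K(x) = c_1 \omega_d^{-1} \Gamma(x) + O(|x|^{-d-1})$.
\end{proof}

\end{appendix}

\end{document}
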